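# Learning intersections of halfspaces on the hypercube in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn intersections of $k$ arbitrary halfspaces to error $\varepsilon$, from uniformly random examples on $\{\pm1\}^n$, in time $n^{O(L)}2^{O(L^2\log L)}$, where $L=\ln(10k/\varepsilon)$. For $k,1/\varepsilon\le\mathrm{poly}(n)$ this is $n^{O(\log n\log\log n)}$. The best previous bound was $2^{\tilde O(\sqrt n)}$ even for $k=2$ and $\varepsilon=1/n$. We also obtain a quasi-polynomial algorithm for Gaussian inputs, and we determine the optimal dependence on the error in low-weight approximation of halfspaces.

## 1. Previous work and new results

### Previous work

**The hypercube.** Klivans, O'Donnell and Servedio [KOS04] learned intersections of $k$ halfspaces under the uniform distribution in time $n^{O(k^2/\varepsilon^2)}$. Kane [Kan14] improved this to $n^{O(\log k/\varepsilon^2)}$. Both bounds are trivial when $\varepsilon\le n^{-1/2}$.

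Alman, Patel and Servedio [APS26] gave a distribution-free algorithm with time $\mathrm{poly}(2^{\sqrt n(\log n)^{O(k)}},1/\varepsilon)$. They note that no $2^{o(n)}$ algorithm was previously known even for two halfspaces, the uniform distribution and $\varepsilon=1/n$. Patel and Vempala [PV26] obtained time $\mathrm{poly}(k,1/\varepsilon,1/\rho)\exp(O(\sqrt{n\log(1/\rho)\log k}))$ assuming a margin $\rho$.

For the special case of $k$-clause CNF formulas, time $n^{O(\log(k/\varepsilon))}$ has been known since 1990 [Ver90]. It has remained open whether arbitrary halfspaces admit any bound quasi-polynomial in $n$, $k$ and $1/\varepsilon$.

**Gaussian inputs in $\mathbb R^d$.** Known bounds include $d^{O(\log k)/\mathrm{poly}(\varepsilon)}$ [KOS08] and $\mathrm{poly}(d)(k/\varepsilon)^{O(k)}$ [Vem10]. Following work on a single halfspace [DRZ24], Diakonikolas, Iakovidis, Kane and Ma [DIKM26] obtained $d^{O(L)}\exp(L^{O(L)})$, also for one-sided noise and somewhat more general marginals. None of these is quasi-polynomial in $k$ and $1/\varepsilon$ jointly.

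**Low-weight approximation.** De, Diakonikolas, Feldman and Servedio [DDFS14] showed that every halfspace is $\eta$-close to one with integer weights at most $\sqrt n\,(1/\eta)^{O(\log^2(1/\eta))}$. The known lower bound is $\max\{\Omega(\sqrt n),(1/\eta)^{\Omega(\log\log(1/\eta))}\}$, from work of Håstad, Goldberg and Servedio (see [DDFS14]).

### Results

Let $n\ge2$, $0<\varepsilon<1/2$ and $L=\ln(10k/\varepsilon)$. A learner receives independent copies of $(x,y)$, where the label $y\in\{0,1\}$ may be random given $x$. Time counts real arithmetic operations. All implied constants are absolute and are not optimized.

**Theorem 1.** There are a constant $C$ and an algorithm with the following guarantee. Let $x$ be uniform on $\{\pm1\}^n$, and let $A$ be an intersection of $k$ halfspaces with $\Pr[y=1,x\notin A]\le e^{-CL}$. The algorithm uses $n^{O(L)}$ examples and time
$$n^{O(L)}\,2^{O(L^2\log L)}.$$
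With probability at least $9/10$, it outputs an intersection $\hat A$ of $O(k\log(1/\varepsilon))$ halfspaces such that
$$\Pr[y=1,x\notin\hat A]\le\varepsilon,\qquad \Pr[y=0,x\in\hat A]\le\Pr[y=0,x\in A]+\varepsilon. \tag{1}$$

Taking $y=1_A(x)$ gives error at most $2\varepsilon$, which answers the question above. There is no assumption on weights or margins. The theorem also covers the reliable model of [KKM12], in which labels inside $A$ are arbitrary.

The time is $n^{O(\log(k/\varepsilon))}$ whenever $k/\varepsilon\le n^{O(1/\log\log n)}$, matching the bound for CNF formulas. If in addition $k^{-O(1)}\le\varepsilon\le1/4$, this is optimal among statistical query algorithms, up to the constant in the exponent. Indeed, a parity of $\lfloor\log_2k\rfloor+1$ bits is an intersection of at most $k$ halfspaces, and these parities have statistical query complexity $n^{\Omega(\log k)}$ [BFJ+94]. Our algorithm uses the data only through averages of bounded functions.

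**Theorem 2.** For inputs from $N(0,I_d)$, under the same assumption on the labels, guarantee (1) is achieved by a randomized classifier with probability at least $9/10$, in time $d^{O(L)}2^{O(L^2)}$.

**Theorem 3.** For every halfspace $f:\{\pm1\}^n\to\{\pm1\}$ and $0<\eta\le1/10$, there is an affine function $\ell$ with
$$\|\ell\|\le(1/\eta)^{O(\log\log(1/\eta))}\quad\text{and}\quad\Pr[f(x)\ell(x)<1]\le\eta .$$
Here $\|\ell\|$ is the Euclidean norm of the $n+1$ coefficients. Moreover, $f$ is $\eta$-close to a halfspace with integer weights of Euclidean norm at most $\sqrt n\,(1/\eta)^{O(\log\log(1/\eta))}$.

This matches the lower bound in each of the two parameters.

## 2. The idea

Our approach has a loose parallel in the $\ell_1$-BranchHull program of Aghasi, Ahmed, Hand and Joshi [AAHJ18]. They recover the factors of a product measurement when the signs of the factors are known. The signs let them replace a nonconvex equation by one-sided convex constraints in the natural parameter space. A small-ball estimate then shows that the tight constraints pin down the truth.

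Our label is also a product: $y=\prod_j1\{\ell_j(x)\le0\}$. A positive example reveals the sign of every factor. So each $\ell_j$ lies in the convex cone of affine functions that are nonpositive on positive examples, and we can look for one factor at a time.

Membership in this cone implies that $h=ye^{\beta\ell_j}$ lies in $[0,1]$ at every scale $\beta>0$. Nearly tight constraints keep the mean of $h$ from being small. If we know $\beta\ell_j$ up to an error $\theta\cdot x$, then reweighting the positive examples gives access to $he^{-\theta\cdot x}$. A small-ball estimate shows that a random restriction of this function reveals part of $\theta$ with probability $e^{-O(L)}$. We correct the error, increase $\beta$ by a constant factor, and repeat. Theorem 3 limits the number of rounds to $O(L\log L)$.

We use the one-sided viewpoint of [AAHJ18], not its theorems. Other borrowed ingredients are low-degree Fourier estimation [LMN93], density-restoring restrictions [GPW17], sequences of lucky random updates [DRZ24, APS26], and the passage from one-sided learning to intersections [KKM12].

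## 3. Preliminaries

Write $|\cdot|$ for the Euclidean norm, and put
$$\psi(t)=\ln\cosh t,\qquad \Psi(\theta)=\sum_i\psi(\theta_i)=\ln\mathbb E\,e^{\theta\cdot x}.$$
We use five elementary facts.

* **(F1)** $\psi''\le1$, $\psi(t)\le t^2/2$, and $\psi(at)\le a^2\psi(t)$ for $a\ge1$. The last holds because $\tanh(t)/t$ decreases for $t>0$.
* **(F2)** $st\le\psi(t)+s^2$ for $|s|\le1$. Indeed, the convex conjugate of $\psi$ is $\frac{1+s}2\ln(1+s)+\frac{1-s}2\ln(1-s)\le s^2$. In particular $|t|\le\psi(t)+1$.
* **(F3)** $|t-\tanh t|\le\psi(t)$, by comparing derivatives.
* **(F4)** $\psi(t)\ge\frac13\min(t^2,|t|)$, by (F1), convexity and $\psi(1)>1/3$.
* **(F5)** If $\mu$ is uniform on a subcube and $\pi$ is any distribution on it, then $|\mathbb E_\pi x-\mathbb E_\mu x|^2\le2\,\mathrm{KL}(\pi\|\mu)$. This follows from subadditivity of entropy and Pinsker's inequality.

A *random restriction* $z\in\{-1,0,1\}^m$ is obtained from a uniform $x\in\{\pm1\}^m$ by replacing each coordinate with $0$ independently with probability $1/2$. Identify a function $F$ on the cube with its multilinear extension. Then $F(z)=\mathbb E[F(x)\mid z]$. Define the vector
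$$\partial F(z)=\mathbb E[F(x)(x-z)\mid z].$$
Its $i$-th coordinate is $1\{z_i=0\}$ times the $i$-th partial derivative of $F$ at $z$. Orthogonality of monomials gives
$$N(F)^2:=\mathbb E_z\big[F(z)^2+|\partial F(z)|^2\big]=\sum_S(1+|S|)2^{-|S|}\hat F(S)^2. \tag{2}$$
Thus $N$ is a norm. The multiplier in (2) is at most $\min\{1,\,2(3/4)^{|S|}\}$.

## 4. One correction step

Throughout this section, $\Lambda\ge2^{19}$, and $h:\{\pm1\}^m\to[0,1]$ and $\theta\in\mathbb R^m$ satisfy
$$\Psi(\theta)\le\Lambda,\qquad \mathbb E\big[h(x)e^{-\theta\cdot x/2}\big]\ge e^{-\Lambda/16}. \tag{3}$$
Let $H(x)=h(x)e^{-\theta\cdot x}$ on the cube.

**Lemma 4 (small-ball estimate).** Suppose also that $\Psi(\theta)\ge\Lambda/2$. With probability at least $e^{-2\Lambda}$ over $z$, we have $H(z)\ge e^{-3\Lambda}$, and the vector $g=-\partial H(z)/H(z)$ satisfies
$$g\in[-1,1]^m,\qquad \theta\cdot g-|g|^2/2\ge\Lambda/32 .$$

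*Proof.* Put
$$Z(z)=e^{\theta\cdot z}H(z)=\mathbb E\big[h(x)e^{-\theta\cdot(x-z)}\mid z\big].$$
Since $0\le h\le1$, we have $0\le Z\le\prod_{i:z_i=0}\cosh\theta_i\le e^\Lambda$. Averaging first over the erasures gives
$$\mathbb EZ=\mathbb E\Big[h(x)\prod_i\frac{1+e^{-\theta_ix_i}}2\Big]=e^{\Psi(\theta/2)}\,\mathbb E\big[he^{-\theta\cdot x/2}\big]\ge e^{\Lambda/16},$$
because $\Psi(\theta/2)\ge\Psi(\theta)/4\ge\Lambda/8$. Hence
$$\Pr[Z\ge e^{\Lambda/32}]\ge(e^{\Lambda/16}-e^{\Lambda/32})e^{-\Lambda}\ge e^{-\Lambda}.$$
Also $\mathbb Ee^{\theta\cdot z}\le e^\Lambda$, so $\Pr[\theta\cdot z>3\Lambda]\le e^{-2\Lambda}$. With probability at least $e^{-2\Lambda}$, therefore, both $Z\ge e^{\Lambda/32}$ and $\theta\cdot z\le3\Lambda$ hold. These imply $H(z)\ge e^{-3\Lambda}$.

Fix such a $z$. Let $\mu$ be uniform on its subcube, and let $\pi$ have density $H(x)/H(z)$ with respect to $\mu$. Their means are $z$ and $z-g$, so $g\in[-1,1]^m$. By (F5) and $\ln H(x)\le-\theta\cdot x$,
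$$|g|^2/2\le \mathbb E_\pi\ln H(x)-\ln H(z)\le-\theta\cdot(z-g)-\ln H(z)=\theta\cdot g-\ln Z(z).\qquad∎$$

The following procedure takes a multilinear polynomial $p$ and returns a vector $u$.

**Correct($p$).**

1. With probability $1/2$, return $u=0$.
2. Draw a random restriction $z$. If $p(z)\le0$, return $u=0$.
3. Let $\tilde g$ be $-\partial p(z)/p(z)$ with each coordinate clipped to $[-1,1]$.
4. If $|\tilde g_i|\le1/80$, set $u_i=\tilde g_i/2$. Draw the other $u_i$ independently with density $e^{-|t|}/2$.

**Lemma 5.** Assume (3) and $N(p-H)\le4e^{-7\Lambda}$. Let $a=1.001$. With probability at least $e^{-O(\Lambda)}$, the output satisfies $\Psi(a(\theta-u))\le\Lambda$.

*Proof.* By (F1), it suffices to obtain $\Psi(\theta-u)\le(1-1/320)\Lambda$. If $\Psi(\theta)<\Lambda/2$, step 1 does so. Assume otherwise, and condition on reaching step 2.

*Accuracy of $\tilde g$.* By Markov's inequality, $|(p-H)(z)|$ and $|\partial(p-H)(z)|$ are both at most $e^{-5\Lambda}$, except with probability $16e^{-4\Lambda}$. So with probability at least $e^{-2\Lambda}/2$, these bounds and the conclusion of Lemma 4 hold together. Fix such a $z$.

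By (F4), $|\theta|\le\sqrt{3\Lambda}+3\Lambda\le4\Lambda$. Lemma 4 then gives $|g|\le2|\theta|\le8\Lambda$. Clipping cannot increase the distance to $g$, so
$$|\tilde g-g|\le\frac{|\partial(p-H)(z)|+|g|\,|(p-H)(z)|}{p(z)}\le2(1+8\Lambda)e^{-2\Lambda}\le e^{-\Lambda}.$$
Consequently
$$\theta\cdot\tilde g-|\tilde g|^2/2\ge\Lambda/40. \tag{4}$$
By (F2), $\theta\cdot\tilde g/4\le\Lambda+|\tilde g|^2/16$. With (4), this gives $|\tilde g|^2\le16\Lambda$. Thus $J=\{i:|\tilde g_i|>1/80\}$ has at most $102400\Lambda$ elements.

*Coordinates outside $J$.* For $i\notin J$, Taylor's theorem, (F1) and (F3) give
$$\psi(\theta_i-\tilde g_i/2)\le\Big(1+\frac1{160}\Big)\psi(\theta_i)-\frac{\theta_i\tilde g_i}2+\frac{\tilde g_i^2}4 .$$
By (F2), the right side is nonnegative for every $i$, including $i\in J$. Summing it over all $i$ and using (4),
$$\sum_{i\notin J}\psi(\theta_i-u_i)\le\Big(1+\frac1{160}-\frac1{80}\Big)\Lambda=\Big(1-\frac1{160}\Big)\Lambda .$$

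*Coordinates in $J$.* The probability that $|u_i-\theta_i|\le10^{-4}$ for all $i\in J$ is at least
$$\prod_{i\in J}10^{-4}e^{-|\theta_i|-1}\ge(10^{-4}e^{-2})^{|J|}e^{-\Lambda}=e^{-O(\Lambda)}.$$
On that event, $\sum_{i\in J}\psi(\theta_i-u_i)\le10^{-8}|J|/2\le\Lambda/320$. ∎

## 5. Finding one factor

Let $C_0=45\cdot2^{19}$.

**Proposition 6.** Let $x$ be uniform on $\{\pm1\}^n$, let $\lambda,B\ge1$, and put $\alpha=e^{-\lambda}$. There is an algorithm that uses $n^{O(\lambda)}$ examples and time $(n\lambda B)^{O(\lambda)}$, and outputs a list of halfspaces with the following property.

Fix any affine $\ell_0$ with $\|\ell_0\|\le B$ and $\Pr[y=1,\ell_0(x)>0]\le\alpha^{C_0}$. With probability at least $1-\alpha$, the list contains a halfspace $G$ with
$$\Pr[y=1,x\notin G]\le3\alpha,\qquad\Pr[x\in G,\ \ell_0(x)\ge1]\le\alpha. \tag{5}$$

### The algorithm

Set
$$\Lambda=2^{19}\lambda,\quad W=\Lambda/32,\quad M=e^{15\Lambda},\quad D=\lceil160\Lambda\rceil,\quad R=\lceil100\lambda WB\rceil,$$
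$$T=\lceil\log_a(WB)\rceil,\qquad\beta_t=a^{t-T},\qquad q(x)=\Pr[y=1\mid x].$$
Draw one sample, shared by all trials. A *trial* proceeds as follows, with all guesses uniformly random.

1. Guess a subcube $K$ of codimension at most $33\lambda$ and an integer $c_*\in[-R,R]$. Set $v_0=0$, a vector indexed by the free coordinates of $K$.
2. For $t=0,\dots,T-1$, consider the function on $K$
$$F_t(x)=q(x)\min\{M,e^{v_t\cdot x+\beta_tc_*}\}.$$
Estimate its Fourier coefficients of degree at most $D$, obtaining a polynomial $p_t$. Set $v_{t+1}=a\,(v_t+\mathrm{Correct}(p_t))$.
3. Extend $v_T$ by zeros to $\mathbb R^n$. Then, $\lceil4\Lambda\rceil$ times, guess a coordinate and an integer in $[-R,R]$, and add the integer to that coordinate. Call the result $\tilde w$.
4. Guess an integer $\tilde c\in[-R,R]$ and output $\{x:\tilde w\cdot x+\tilde c\le0\}$.

The list consists of the empty halfspace and the outputs of $(n\lambda B)^{O(\lambda)}$ independent trials.

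### Proof of Proposition 6

**Step 1: the sample.** Let $\chi_S(x)=\prod_{i\in S}x_i$. If $K$ has codimension $r$, then
$$\hat F_t(S)=2^r\int_0^M\mathbb E\big[y\,1_K(x)\chi_S(x)\,1\{v_t\cdot x+\beta_tc_*>\ln\xi\}\big]\,d\xi .$$
Our estimate is the same expression with the empirical mean.

There are $n^{O(\lambda)}$ pairs $(K,S)$ and $2^{O(n^2)}$ halfspaces on the cube. By Hoeffding's inequality and a union bound, $n^{O(\lambda)}$ examples estimate all these integrands simultaneously to any prescribed accuracy $n^{-O(\lambda)}$. So with probability at least $1-\alpha/2$, in every possible trial and round,
$$\sum_{|S|\le D}(\hat p_t(S)-\hat F_t(S))^2\le e^{-14\Lambda}. \tag{6}$$
Fix such a sample. It remains to show that one trial achieves (5) with probability at least $(n\lambda B)^{-O(\lambda)}$, unless the empty halfspace already does.

**Step 2: the nearly tight constraints.** If $\Pr[y=1,\ell_0\le0]<\alpha$, the empty halfspace satisfies (5). Otherwise, let $s$ be the least number in $[1,\infty)$ with
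$$\Pr[y=1,\,-s\le\ell_0\le0]\ge\alpha .$$
Put $\ell=(W/s)\ell_0=w\cdot x+c$, so that $\|\ell\|\le WB$. The function $\sigma=q\,1\{-W\le\ell\le0\}$ takes values in $[0,1]$ and has mean at least $\alpha$.

Starting from the whole cube, let $\nu$ be the distribution proportional to $\sigma$ on the current subcube. If a free coordinate has $|\mathbb E_\nu x_i|>1/32$, fix it to its more likely value. This multiplies the average of $\sigma$ by more than $33/32$, so the process stops within $33\lambda$ steps.

Call the final subcube $K$, and let $b$ be the mean of its free coordinates under $\nu$. Then
$$\mathbb E_K\sigma\ge\alpha,\qquad\max_i|b_i|\le1/32,\qquad|b|^2\le2\lambda,$$
where the last bound is (F5). For every $\theta$ with $\Psi(\theta)\le\Lambda$, applying (F2) to the numbers $32b_i$ gives
$$\theta\cdot b\le\Lambda/32+32|b|^2\le\Lambda/32+64\lambda. \tag{7}$$

On $K$, write $\ell=w'\cdot x+c'$ in the free coordinates. Condition on the trial guessing this $K$ and $c_*=\lfloor c'\rfloor$, which lies in $[-R,R]$. This has probability at least $n^{-O(\lambda)}/(2R+1)$. The function $\ell_*=w'\cdot x+c_*$ satisfies $\ell-1\le\ell_*\le\ell$ on $K$.

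**Step 3: the rounds.** Let $\theta_t=\beta_tw'-v_t$. We maintain the invariant $\Psi(\theta_t)\le\Lambda$. It holds initially because $|\theta_0|\le1$.

Suppose it holds at time $t$. On $K$, define
$$h=q\,1\{\ell\le0\}\,e^{\beta_t\ell_*},\qquad H=he^{-\theta_t\cdot x}=q\,1\{\ell\le0\}\,e^{v_t\cdot x+\beta_tc_*}.$$
Since $0<\beta_t\le1$, we have $e^{-W-1}\sigma\le h\le1$. Jensen's inequality under $\nu$ and (7) give
$$\mathbb E_K\big[he^{-\theta_t\cdot x/2}\big]\ge e^{-W-1}\alpha\, e^{-\theta_t\cdot b/2}\ge e^{-3\Lambda/64-33\lambda-1}\ge e^{-\Lambda/16}.$$
So (3) holds.

Next we compare $F_t$ with $H$.

* Where $\ell>0$, we have $(F_t-H)^2\le M^2q$. Also $\mathbb E_K[q1\{\ell>0\}]\le2^{33\lambda}e^{-45\Lambda}\le e^{-44\Lambda}$.
* Where $\ell\le0$, the number $E=e^{v_t\cdot x+\beta_tc_*}$ is at most $e^{-\theta_t\cdot x}$, and $|F_t-H|\le E\,1\{E>M\}\le E^2/M$.

Since $\Psi(4\theta_t)\le16\Lambda$, it follows that
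$$\mathbb E_K(F_t-H)^2\le M^2e^{-44\Lambda}+M^{-2}e^{16\Lambda}=2e^{-14\Lambda}.$$
By (2), the part of $F_t$ of degree above $D$ has squared $N$-norm at most $2(3/4)^DM^2\le e^{-14\Lambda}$. Together with (6), these bounds give $N(p_t-H)\le4e^{-7\Lambda}$.

We have $\theta_{t+1}=a(\theta_t-u)$, where $u$ is the output of Correct. By Lemma 5, the invariant survives with conditional probability at least $e^{-O(\Lambda)}$. Therefore $\Psi(w'-v_T)\le\Lambda$ with probability at least $e^{-O(\Lambda T)}\ge(2\lambda B)^{-O(\lambda)}$.

**Step 4: the final guesses.** By (F4), at most $3\Lambda$ coordinates of $w'-v_T$ exceed $1$ in absolute value, and the others have squared sum at most $3\Lambda$. These large coordinates and the fixed coordinates of $K$ number at most $4\Lambda$. On each of them, the error is at most $\max(\Lambda+1,WB)\le R$.

With probability at least $(nR)^{-O(\Lambda)}$, step 3 of the trial reduces each of these errors to at most $1/2$ and changes nothing else. Then $|\tilde w-w|^2\le4\Lambda$, and Hoeffding's inequality gives
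$$\Pr_x\big[|(\tilde w-w)\cdot x|>W/4\big]\le2e^{-W^2/(128\Lambda)}=2e^{-4\lambda}\le\alpha .$$
Call these points $x$ *exceptional*.

With probability at least $1/(2R+1)$, the guess $\tilde c$ is within $1$ of $c-W/2$ if $s=1$, or within $1$ of $c+W/2$ if $s>1$. Let $G$ be the resulting halfspace. Since $W/4+1<W/2$, the following hold for nonexceptional $x$.

* If $s=1$, then $x\in G$ implies $\ell_0(x)<1$, and $x\notin G$ implies $\ell_0(x)>0$.
* If $s>1$, then $x\in G$ implies $\ell_0(x)<0$, and $x\notin G$ implies $\ell_0(x)>-s$. In this case, minimality of $s$ gives $\Pr[y=1,-s<\ell_0\le0]\le\alpha$.

In both cases (5) follows. The product of the success probabilities is at least $(n\lambda B)^{-O(\lambda)}$. Each trial takes time $Tn^{O(\lambda)}$, and the stated number of trials makes the failure probability at most $\alpha/2$. ∎

## 6. Proof of Theorem 3

It suffices to treat $\omega:=\ln(1/\eta)\ge10$ and to obtain error $O(\eta)$, since we can then decrease $\eta$ by a constant factor.

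The next lemma combines the Fourier method of Esseen and Halász with dissociated sets, both standard in Littlewood–Offord theory (see [TV06, RV08]). Reducing weights by Diophantine approximation goes back to [FT87].

**Lemma 7.** There is a constant $C_1$ with the following property. Let $0<\delta\le1$, and let $w\in\mathbb R^m$ satisfy $\Pr[|w\cdot x|\le1]\ge\eta$ and $|w|\ge(\omega/\delta)^{C_1\omega}$. Then some $t\in[4/|w|,1/8]$ has $\operatorname{dist}(tw,\mathbb Z^m)\le\delta$.

*Proof.* Write $\Delta(t)=\operatorname{dist}(tw,\mathbb Z^m)$. We have $|\cos\pi s|\le\exp(-2\operatorname{dist}(s,\mathbb Z)^2)$. So for a standard Gaussian $t$,
$$\mathbb E_te^{-2\Delta(t)^2}\ge\mathbb E_t\prod_i\cos(\pi tw_i)=\mathbb E_xe^{-\pi^2(w\cdot x)^2/2}\ge e^{-5}\eta\ge3\eta^2 .$$
The events $\Delta(t)^2>\omega$ and $|t|>\omega$ each contribute at most $\eta^2$ to the left side. Hence
$$U=\{t\in[-\omega,\omega]:\Delta(t)\le\sqrt\omega\}$$
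has Lebesgue measure at least $\eta^2$.

Choose a maximal set $I$ of indices such that $|\sum_{j\in I}\gamma_jw_j|>1$ for all nonzero $\gamma\in\{0,\pm1\}^I$. Given the coordinates outside $I$, at most one sign pattern on $I$ has $|w\cdot x|\le1$. So $\eta\le2^{-|I|}$, and $|I|\le2\omega$. By maximality, every weight can be written as
$$w_i=\sum_{j\in I}\gamma_{ij}w_j+\kappa_i,\qquad\gamma_{ij}\in\{0,\pm1\},\quad|\kappa_i|\le1 .$$

Partition $U$ according to the position of $t$ in intervals of length at most $1/8$, and the positions of $tw_j\bmod1$, for $j\in I$, in arcs of length at most $1/(16\omega)$. Some part $U_1$ has measure at least $\omega^{-O(\omega)}$. Fix $t_0\in U_1$.

For $t\in U_1$ and $j\in I$, let $r_j(t)\equiv(t-t_0)w_j\pmod 1$ with $|r_j(t)|\le1/(16\omega)$. Define a vector $e(t)$ by
$$e_i(t)=\sum_{j\in I}\gamma_{ij}r_j(t)+(t-t_0)\kappa_i .$$
Then $e_i(t)\equiv(t-t_0)w_i\pmod1$ and $|e_i(t)|\le1/4$. Therefore $|e(t)|=\Delta(t-t_0)\le2\sqrt\omega$. Moreover, all the vectors $e(t)$ lie in one subspace of dimension at most $|I|+1$.

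Partition the ball of radius $2\sqrt\omega$ in that subspace into $(\omega/\delta)^{O(\omega)}$ Borel sets of diameter at most $\delta$. One of them has a preimage $U_2\subseteq U_1$ of measure at least $(\delta/\omega)^{O(\omega)}$. This exceeds $4/|w|$ if $C_1$ is large. So there are $t_1,t_2\in U_2$ with $4/|w|\le t_2-t_1\le1/8$, and
$$\Delta(t_2-t_1)\le|e(t_2)-e(t_1)|\le\delta.\qquad∎$$

*Proof of Theorem 3.* Multiply the constant term by an extra uniform sign. We may then assume $f(x)=\operatorname{sign}(w^*\cdot x)$ on $\{\pm1\}^{n+1}$, with $w^*\cdot x$ never zero. For any $w$, the function $f(x)\,w\cdot x$ is even, so setting the extra sign back to $1$ does not change its distribution.

Take $B_0=\omega^{C_2\omega}$, with $C_2$ a constant large enough that $B_0\ge1/\eta$ and
$$b\ge\big(\omega\sqrt{32\ln(4b)}\big)^{C_1\omega}\quad\text{for all }b\ge B_0. \tag{8}$$
Let $\mathcal W$ be the set of $w$ satisfying
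$$|w|\ge B_0,\qquad\Pr[f(x)\,w\cdot x<0]\le\frac1{|w|},\qquad\Pr[|w\cdot x|<1]\le\eta+\frac1{|w|}.$$
This set contains all large multiples of $w^*$. It is closed, because both probabilities are lower semicontinuous in $w$. Choose $w\in\mathcal W$ of minimum norm. We claim that $|w|<3B_0$.

Suppose not. Then $\Pr[|w\cdot x|\le1]\ge\eta$, since otherwise a slightly smaller multiple of $w$ would lie in $\mathcal W$. By (8), Lemma 7 applies with $\delta=(32\ln(4|w|))^{-1/2}$. It gives $tw=v+e$, with $v$ an integer vector and $|e|\le\delta$. Put
$$w'=\frac{v/2+e}t=\frac w2+\frac e{2t}.$$
Since $t\ge4/|w|$, we have $B_0\le\frac38|w|\le|w'|\le\frac58|w|$.

By Hoeffding's inequality, $|e\cdot x|\le1/4$ except with probability $1/(2|w|)$. For such $x$ there are two cases.

* If $v\cdot x=0$, then $w'\cdot x=w\cdot x$.
* Otherwise $|v\cdot x|\ge1$. Then $w'\cdot x$ and $w\cdot x$ both have the sign of $v\cdot x$, and $|w'\cdot x|\ge1/(4t)\ge2$.

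So each probability in the definition of $\mathcal W$ grows by at most $1/(2|w|)$. Since $3/(2|w|)\le1/|w'|$, we get $w'\in\mathcal W$, contradicting minimality.

Hence $|w|<3B_0$, and $\Pr[f(x)\,w\cdot x<1]\le\eta+2/B_0\le3\eta$. This proves the first assertion.

For integer weights, multiply $w$ by $\tau=2\sqrt{(n+1)\omega}$ and round each coordinate. The rounding vector has norm at most $\sqrt{n+1}/2$. By Hoeffding's inequality, it changes the value at $x$ by $\tau$ or more with probability at most $2e^{-8\omega}\le\eta$. The rounded vector has norm at most $\sqrt n\,\omega^{O(\omega)}$. ∎

## 7. Proofs of Theorems 1 and 2

Set $\lambda=2L$, so that $\alpha=\varepsilon^2/(100k^2)$. Let $\eta=\alpha^{C_0}/4$, and choose the constant $C$ so that $e^{-CL}\le\eta$.

**Lemma 8.** Let $x$ be uniform on $\{\pm1\}^n$. Suppose there are affine functions $\ell_1,\dots,\ell_k$ of norm at most $B$ with $\Pr[y=1,\ell_j>0]\le\alpha^{C_0}$ for each $j$. Using $n^{O(L)}$ examples and time $(nLB)^{O(L)}$, we can find, with probability at least $9/10$, an intersection $\hat A$ of $r=\lceil k\ln(4/\varepsilon)\rceil$ halfspaces such that
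$$\Pr[y=1,x\notin\hat A]\le\varepsilon,\qquad\Pr[y=0,x\in\hat A]\le\Pr[y=0,\max_j\ell_j<1]+\varepsilon/2 .$$

*Proof.* Run Proposition 6. With probability at least $1-k\alpha$, the list contains for each $j$ a halfspace $G_j$ satisfying (5) for $\ell_j$.

Draw $\mathrm{poly}(n,k,1/\varepsilon)$ fresh examples. With probability at least $19/20$, they estimate $\Pr[y=1,x\notin P]$ and $\Pr[y=0,x\in P]$ within $\alpha$ for all $2^{O(rn^2)}$ intersections $P$ of at most $r$ halfspaces.

Discard each listed $G$ whose empirical value of $\Pr[y=1,x\notin G]$ exceeds $4\alpha$. Every $G_j$ survives. Any intersection of $r$ survivors excludes positive examples of total probability at most $5r\alpha\le\varepsilon$.

Choose $r$ survivors greedily, each time excluding as many of the remaining negative examples as possible. Let $m_t$ be the empirical mass of negative examples remaining after $t$ choices, and let $m_*$ be their empirical mass in $\bigcap_jG_j$. Some $G_j$ excludes at least $(m_t-m_*)/k$ of the remaining mass. Thus
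$$m_r-m_*\le(1-1/k)^r\le\varepsilon/4 .$$
By (5) and the accuracy of the estimates,
$$\Pr[y=0,x\in\hat A]\le\Pr[y=0,\max_j\ell_j<1]+(k+2)\alpha+\varepsilon/4 ,$$
and $(k+2)\alpha\le\varepsilon/4$. ∎

*Proof of Theorem 1.* Write $A=\bigcap_jA_j$. Theorem 3 gives affine functions $\ell_j$ of norm at most $B=L^{O(L)}$ such that, outside a set of probability $\eta$, we have $\ell_j\le-1$ on $A_j$ and $\ell_j\ge1$ off $A_j$. Hence
$$\Pr[y=1,\ell_j>0]\le2\eta,\qquad\Pr[x\notin A,\ \max_j\ell_j<1]\le k\eta\le\varepsilon/2 .$$
Lemma 8 gives (1) in time $(nLB)^{O(L)}=n^{O(L)}2^{O(L^2\log L)}$. ∎

*Proof of Theorem 2.* We convert each Gaussian input $X$ to a point of a larger cube. Let $Y_i$ be the monotone function of $X_i$ that has the law of $m^{-1/2}$ times a sum of $m$ uniform signs. Draw a uniformly random block of $m$ signs with sum $\sqrt m\,Y_i$. The $d$ blocks form a uniform $x\in\{\pm1\}^{dm}$, and $Y$ is a linear function of $x$.

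The quantity $\mathbb E|X_i-Y_i|$ equals the $L^1$ distance between the two distribution functions. By the Berry–Esseen and Chebyshev inequalities, it is at most
$$\int\min\{O(m^{-1/2}),t^{-2}\}\,dt=O(m^{-1/4}).$$
Fourth moments are bounded, so Hölder's inequality gives $\mathbb E(X_i-Y_i)^2=O(m^{-1/6})$. The differences $X_i-Y_i$ are independent and centered. So for some $m=e^{O(L)}$, every fixed unit vector $u$ satisfies
$$\Pr[|u\cdot(X-Y)|>\alpha]\le\eta .$$

Write $A_j=\{u_j\cdot X\le b_j\}$ with $|u_j|=1$. Clip $b_j$ to $[-1/\eta,1/\eta]$, which changes $A_j$ on probability at most $\eta$. Put
$$\ell_j(x)=(u_j\cdot Y-b_j-\alpha)/\alpha .$$
Then $\|\ell_j\|\le e^{O(L)}$ and $\Pr[y=1,\ell_j>0]\le3\eta$.

Outside an event of probability $2\eta$, the conditions $X\notin A_j$ and $\ell_j<1$ force $b_j<u_j\cdot X<b_j+3\alpha$. This slab has probability at most $2\alpha$. Hence
$$\Pr[X\notin A,\ \max_j\ell_j<1]\le2k(\alpha+\eta)\le\varepsilon/2 .$$
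Apply Lemma 8 with $n=dm$ and $B=e^{O(L)}$, and classify a new input by converting it in the same way. The time is $d^{O(L)}2^{O(L^2)}$. ∎

## 8. What remains open

We do not obtain time $\mathrm{poly}(n,1/\varepsilon)$ on the cube for fixed $k\ge2$. For fixed $k$ and Gaussian inputs, the algorithm of [Vem10] remains faster than Theorem 2. We also do not know whether the factor $2^{O(L^2\log L)}$ in Theorem 1 can be removed.
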